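\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bb}{\mathbf{b}}
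\newcommand{\rP}{\mathrm{P}}
\newcommand{\rG}{\mathrm{G}}
\let\phi=\varphi
\let\epsilon=\varepsilon

\title[Freeness and Concentration]{Freeness and Concentration:
Random Matrices without Invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that concentration of measure, with no invariance and no
independence among the entries, makes independent random matrices
strongly asymptotically free over the deterministic matrices. The same
method shows that arbitrary bounded independent $N\times N$ matrices
become nearly free after conditioning on $O(N\log N)$ bits. Under a
Poincar\'e inequality at the usual scale, the fluctuations obey a single
rule, which contains both real and complex second order freeness.
\end{abstract}

\maketitle

\section{Introduction}

Voiculescu's theorem on asymptotic freeness \cite{v1} reduces the joint
distribution of independent large random matrices to their individual
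distributions. Independence alone is not enough for this, as diagonal
matrices show, and the known forms of the theorem add a structural
hypothesis. Typically the entries are Gaussian or independent (see
\cite{v1}, \cite{dy}, \cite{sh}), or the law is invariant under
conjugation by a large group (see \cite{v1}, \cite{af}, \cite{acdgm}).
In some of these models the conclusion is freeness with amalgamation
over the diagonal.

The same holds for strong asymptotic freeness, where operator norms
converge as well as traces. Haagerup and Thorbj{\o}rnsen \cite{ht}
proved it for the {\sc gue}. It was extended to Wigner matrices
\cite{an}, to unitarily invariant ensembles \cite{cm}, and to random
permutations \cite{bc}, \cite{cgtv}; see \cite{vh} for a survey. The
most general results without invariance are those of Bandeira,
Boedihardjo and van Handel \cite{bbv} for Gaussian matrices whose
entries have a covariance matrix of norm $o(\log^{-3}N)$, their
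operator-valued form in \cite{jlnp}, and the extension to sums of small
independent matrices in \cite{bv}. There the limits are semicircular.

For fluctuations even the answer depends on the symmetry. Unitary
invariance gives the complex second order freeness of \cite{ms} and
\cite{mss}, and orthogonal invariance gives the real second order
freeness of Redelmeier (see \cite{re}, \cite{mp1}). Mingo and Popa
\cite{mp2} reconciled the two rules for unitarily invariant ensembles by
proving that these are asymptotically free from their transposes. Their
proofs rest on the Weingarten calculus, and so they leave open how much
of the theory is really due to invariance.

We shall show that concentration of measure can replace all of this
structure. Let $v^2$ be the constant in a logarithmic Sobolev or a
Poincar\'e inequality for the joint law of the entries of an ensemble.
For the classical ensembles $v^2$ has order $1/N$. We need only
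$v^2=o(\log^{-2}N)$ for the first inequality, or $v^2=o(\log^{-4}N)$ for
the second. Suppose that several independent ensembles are concentrated
in this sense, that each converges strongly on its own, and that the
expectation of any polynomial in one of them is asymptotically a scalar
matrix. Then \emph{the ensembles are strongly asymptotically free}
(Corollary \ref{cor:scalar}). When the expectations are not scalar, the
same is true with amalgamation over the deterministic matrices. This is
our main result, Theorem \ref{thm:strong}. It comes from estimates for
fixed $N$ (Theorems \ref{thm:weak} and \ref{thm:inverse}), and the
individual limits need not be semicircular.

Here is a simple case. Let $W=(w_{jk})$ be a Haar unitary, let $F$ be
the matrix with entries $|w_{jk}|+|w_{kj}|$, and put $U=W\exp(iF)$. The
construction singles out a basis and is far from polynomial in $W$.
However, $U$ is a Lipschitz function of $W$, and $\E(U^n)=0$ for
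$n\geq1$ because $zU$ has the law of $U$ when $|z|=1$. This is all that
we need. For two independent copies, the eigenvalues of
$U_1+U_1^*+U_2+U_2^*$ follow the Kesten--McKay law, and the norm tends
to $2\sqrt3$. In the same way, \emph{any} $s\geq2$ independent
concentrated unitaries with mean zero satisfy
$\|U_1+\cdots+U_s\|\to2\sqrt{s-1}$ (Corollary \ref{cor:unitary}).

We prove two further theorems. The first assumes nothing beyond
boundedness and independence: any such matrices become nearly free over
the deterministic matrices once $O(N\log N)$ bits are revealed, although
they may contain on the order of $N^2$ bits (Theorem
\ref{thm:arbitrary}). This is optimal up to the logarithm. The second
says that when $v^2=O(1/N)$ the fluctuations are always given by spoke
and reversed spoke diagrams (Theorem \ref{thm:second}). Symmetry only
determines the weight of a spoke. We also answer, by an elementary
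example, the question with which \cite{mp2} ends.

The main new step is Proposition \ref{prop:creation}. On any space of
functions of moderate dimension, it writes multiplication by a centered
concentrated matrix as $\ell+\ell^*$, where the operators $\ell$ coming
from independent matrices have almost orthogonal ranges. For Gaussian
matrices one has the usual splitting on the symmetric Fock space; for
recent uses of Fock spaces in the study of norms see \cite{sh2},
\cite{bknpw} and the references there. In general we have no Fock space
and no integration by parts, and we obtain $\ell$ by dualizing a
non-commutative Khintchine inequality, in the spirit of Lust-Piquard and
Pisier \cite{lp}. The passage to norms uses Voiculescu's subordination
\cite{v2} and Pisier's linearization argument \cite{pi}. Theorem
\ref{thm:inverse} is a counterpart for random matrices of Lehner's
variational formulas \cite{le}. We note that our hypothesis of
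concentration excludes discrete models such as random permutations.

The rest of the paper has five sections. Section 2 fixes the notation
and collects preliminary results, and Section 3 constructs the operators
$\ell$. Section 4 contains the main results on norms, Section 5 treats
arbitrary independent matrices, and Section 6 treats fluctuations.

\section{Preliminaries}

\subsection{Notations}
Throughout $N\geq2$, and $C$ is a universal constant which may change
from line to line. For $A\in M_N=M_N(\bC)$ we write $\Tr(A)$ for the
trace, $\tr(A)=N^{-1}\Tr(A)$, $A^t$ for the transpose, and $\|A\|$ for
the operator norm. The Euclidean norm of a vector or a tensor is
$|\cdot|$; in particular $|A|^2=\Tr(A^*A)$. We fix an orthonormal basis
$(e_\alpha)$ of the real Euclidean space of Hermitian matrices. The top
of the spectrum of a self-adjoint element $a$ is $\lmax(a)$.

Random matrices are bounded unless we say otherwise. The expectation
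$\E(A)$ is taken entry by entry, so it is a matrix, and $A$ is
\emph{centered} if $\E(A)=0$. Independent families are realized on a
product probability space $\Omega_1\times\cdots\times\Omega_s$, and a
matrix \emph{of color $i$} is a function on $\Omega_i$. A word
$A_1\cdots A_m$ in colored matrices is \emph{alternating} if adjacent
letters have different colors. It is \emph{cyclically alternating} if
$A_m$ and $A_1$ also have different colors.

An \emph{ensemble} is a sequence, indexed by infinitely many sizes $N$,
of tuples of a fixed number of Hermitian $N\times N$ random matrices
with uniformly bounded norms. The index $N$ is usually suppressed.
Non-Hermitian matrices enter through their real and imaginary parts.

\subsection{Concentrated ensembles}

\begin{definition}
Let $Z$ be a random vector in a Euclidean space and let $v>0$.
\begin{enumerate}
\item[(\textit{i})] $Z$ satisfies $\rP(v)$ if
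$\operatorname{Var}f(Z)\leq v^2\E|\nabla f(Z)|^2$ for all smooth $f$.
\item[(\textit{ii})] $Z$ satisfies $\rG(v)$ if
$\E e^{f(Z)-\E f(Z)}\leq e^{L^2v^2/2}$ whenever $f$ is $L$-Lipschitz.
\item[(\textit{iii})] $Z$ is \emph{$v$-subgaussian} if
$\|\langle u,Z-\E Z\rangle\|_{L^p}\leq v\sqrt p$ for all unit vectors
$u$ and all $p\geq1$.
\end{enumerate}
An ensemble is \emph{concentrated} if it satisfies $\rG(v_N)$ with
$v_N\log N\to0$, or $\rP(v_N)$ with $v_N\log^2N\to0$.
\end{definition}

We use the following standard facts; see \cite{led}. A logarithmic
Sobolev inequality with constant $v^2$ implies $\rP(v)$ and $\rG(v)$. A
vector satisfying $\rG(v)$ is $Cv$-subgaussian. A pair of independent
vectors satisfying $\rP(v)$ satisfies $\rP(v)$. If $\Phi$ is smooth and
$L$-Lipschitz near the support of $Z$, then both $\rP$ and $\rG$ pass to
$\Phi(Z)$ with $Lv$ in place of $v$; smoothness is not needed for $\rG$.
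This applies, with $L$ independent of $N$, to a polynomial in an
ensemble and in bounded deterministic matrices. It also applies to
$X\mapsto f(X)$ when $f:\bR\to\bR$ is smooth and $L$-Lipschitz.

Either of $\rP(v)$ and $\rG(v)$ gives
$\Pr(|f(Z)-\E f(Z)|\geq t)\leq Ce^{-t/(Cv)}$ for $1$-Lipschitz $f$.
Applying this to one color at a time and using the Borel--Cantelli
lemma, we see that
\begin{equation}\label{eq:as}
f_N-\E f_N\longrightarrow0\quad\text{almost surely}
\end{equation}
when $f_N$ is the norm, or the normalized trace, of a fixed polynomial
in independent concentrated ensembles.

In Section 3 concentration enters only through one quantity.

\begin{definition}
Let $A$ be a Hermitian random matrix and write
$A-\E(A)=\sum_\alpha x_\alpha e_\alpha$. For $q\geq2$ let
\[
\kappa_q(A)=\sup\Big(\E\Big\|\sum_\alpha x_\alpha
Y_\alpha\Big\|^q\Big)^{1/q}.
\]
The supremum is over all $d\leq e^q$ and all deterministic Hermitian
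$Y_\alpha\in M_d$ with $\sum_\alpha Y_\alpha^2\leq I$.
\end{definition}

The next lemma is known. Part (\textit{ii}) is a special case of the
results of Huang and Tropp \cite{hut}, whose argument we recall.

\begin{lemma}\label{lemma:khintchine}
\emph{(\textit{i})} If $A$ is $v$-subgaussian, then
$\kappa_q(A)\leq Cv\sqrt q$.

\emph{(\textit{ii})} If $A$ satisfies $\rP(v)$, then
$\kappa_q(A)\leq Cvq$.
\end{lemma}

\begin{proof}
We have $\|\sum x_\alpha Y_\alpha\|=\sup_{t\in T}\langle x,t\rangle$,
where the set $T=\{\pm(\langle u,Y_\alpha u\rangle)_\alpha:|u|=1\}$ lies
in the unit ball. For such a set, Talagrand's majorizing measure theorem
\cite{ta} and the chaining bound \cite[Theorem 3.2]{di} give
\[
\Big\|\sup_{t\in T}\langle x,t\rangle\Big\|_{L^q}\leq
Cv\Big(\E\sup_{t\in T}\langle\gamma,t\rangle+\sqrt q\Big),
\]
with $\gamma$ a standard Gaussian vector. Since
$\E\|\sum\gamma_\alpha Y_\alpha\|\leq\sqrt{2\log(2d)}$ by
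\cite[Theorem 4.1.1]{tr}, this proves (\textit{i}).

For (\textit{ii}), let $x'$ be an independent copy of $x$, let
$F=\sum(x_\alpha-x_\alpha')Y_\alpha$, and let $n\in[q,q+2]$ be an odd
integer. By symmetry $\E(F^n)=0$. The Poincar\'e inequality for the
entries of $F^n$ gives
\[
\E\Tr(F^{2n})\leq2v^2\sum_\alpha\E\Big|\sum_{j=0}^{n-1}F^jY_\alpha
F^{n-1-j}\Big|^2\leq4v^2n^2\E\Tr(F^{2n-2}).
\]
For the last step we diagonalized $F$ and used
$(\sum_j\lambda^j\mu^{n-1-j})^2\leq n^2(\lambda^{2n-2}+\mu^{2n-2})$. By
H\"older's inequality $\E\Tr(F^{2n})\leq d(2vn)^{2n}$. Since
$d\leq e^n$, Jensen's inequality in $x'$ completes the proof.
\end{proof}

\subsection{Results on free products}\label{s:free}
Let $\cA_1,\dots,\cA_s$ be unital $C^*$-algebras, each with a faithful
conditional expectation onto a common unital subalgebra $\cB$. Their
\emph{reduced free product over $\cB$} is a $C^*$-algebra $\cA$
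generated by the $\cA_i$, with a conditional expectation
$\phi:\cA\to\cB$ which extends the given ones and has the following
properties. First, $\phi$ vanishes on \emph{reduced words}, that is, on
alternating products $a_1\cdots a_m$ with $m\geq1$ and all
$\phi(a_k)=0$. These words and $\cB$ span a dense subspace. Second, if
$\phi(w^*a^*aw)=0$ for all $w\in\cA$, then $a=0$.

There are also conditional expectations $\phi_i:\cA\to\cA_i$ with
$\phi\circ\phi_i=\phi$, which vanish on all reduced words other than the
single letters from $\cA_i$; see \cite[Lemma 1.1]{bd}. All of this
remains true after tensoring with $M_k$. We need subordination \cite{v2}
at a real point, and we include a proof of this form.

\begin{lemma}\label{lemma:sub}
Let $a_i\in\cA_i$ be self-adjoint, let $h=a_1+\cdots+a_s$, and let
$\lambda>\lmax(h)$. Put $G=(\lambda-h)^{-1}$ and $g=\phi(G)$. There are
self-adjoint $\omega_1,\dots,\omega_s\in\cB$ such that
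\[
\phi_i(G)=(\omega_i-a_i)^{-1}\qquad\text{and}\qquad
\omega_1+\cdots+\omega_s=\lambda+(s-1)g^{-1}.
\]
\end{lemma}

\begin{proof}
The element $\phi_i(G)$ is positive and invertible. Define
$\omega_i=a_i+\phi_i(G)^{-1}$. This is real analytic in
$\lambda>\lmax(h)$, so it is enough to prove that $\omega_i\in\cB$ when
$\lambda>2\|h\|$.

Let $\cW$ be the closed span of the reduced words whose last letter does
not have color $i$, let $\Pi=\mathrm{id}-\phi$, and let $y=h-a_i$. Then
$\phi_i(\cW)=0$, $\Pi(y)\in\cW$, and $\Pi(h\cW)\subset\cW$. By the
contraction principle there is $w\in\cW$ with $\lambda w=\Pi(y+hw)$.
Hence
\[
(\lambda-h)(1+w)=b-a_i,\qquad\text{where }b=\lambda-\phi(y+hw)\in\cB.
\]
Multiplying by $G$ and applying $\phi_i$, we get $1=\phi_i(G)(b-a_i)$.
So $\omega_i=b$.

Finally $\phi(a_iG)=\phi(a_i\phi_i(G))=\omega_ig-1$. The sum of the left
hand sides over $i$ is $\lambda g-1$, which gives the second identity.
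\end{proof}

\section{Creation Operators for Concentrated Matrices}

\begin{notation}
Let $\ell=(\ell_{jk})$ be an $N\times N$ matrix of operators on a
Hilbert space $K$, regarded as an operator on $\bC^N\otimes K$. We put
\[
\nu(\ell)=\Big\|\sum_{j,k}\ell_{jk}\ell_{jk}^*\Big\|^{1/2}
=\|(\Tr\otimes\,\mathrm{id})(\ell\ell^*)\|^{1/2}.
\]
This is the supremum, over unit vectors $h\in K$, of the
Hilbert--Schmidt norm of the map $u\mapsto\ell^*(u\otimes h)$. So for
unit vectors $u,h$ and a contraction $b\in M_N$ we have
\begin{equation}\label{eq:nu}
\|\ell^*(u\otimes h)\|\leq\nu(\ell),\qquad\nu(b\ell b)\leq\nu(\ell).
\end{equation}
The number $\nu(\ell)$ can be much smaller than $\|\ell\|$.
\end{notation}

\begin{lemma}\label{lemma:orth}
If the entries of $\ell^*$ commute with the entries of $\ell'$, then
$\|\ell^*\ell'\|\leq\nu(\ell)\nu(\ell')$.
\end{lemma}

\begin{proof}
For $\psi=(\psi_j)$ and $\chi=(\chi_l)$ in $\bC^N\otimes K$ we have
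\[
\langle\psi,\ell^*\ell'\chi\rangle
=\sum_{j,k,l}\langle\psi_j,\ell_{kj}^*\ell'_{kl}\chi_l\rangle
=\sum_{j,k,l}\langle(\ell'_{kl})^*\psi_j,\ell_{kj}^*\chi_l\rangle.
\]
By the Cauchy--Schwarz inequality the modulus of the last sum is at most
$\nu(\ell')\|\psi\|\cdot\nu(\ell)\|\chi\|$.
\end{proof}

Let $\Omega$ be a probability space and let $V\subset L^\infty(\Omega)$
be a subspace of dimension $d\leq e^q$, with the inner product of $L^2$.
A random matrix $A$ acts by multiplication on $L^2(\Omega;\bC^N)$, and
we denote by $[A]$ its compression to $\bC^N\otimes V$. Choose an
orthonormal basis $h_1,\dots,h_d$ of $V$ and let
\[
\Omega_V=\{|h_1|^2+\cdots+|h_d|^2\leq e^{2q}\}.
\]
By Markov's inequality $\Pr(\Omega_V)\geq1-e^{-q}$.

\begin{proposition}\label{prop:creation}
For every centered Hermitian random matrix $A$ there is an operator
$\ell$ on $\bC^N\otimes V$ such that
\[
[1_{\Omega_V}A]=\ell+\ell^*\qquad\text{and}\qquad
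\nu(\ell)\leq8\kappa_q(A).
\]
\end{proposition}

\begin{proof}
Write $A=\sum x_\alpha e_\alpha$ and $\kappa=\kappa_q(A)$. Let $\xi$ be
the random column vector with coordinates
$\overline{h_1},\dots,\overline{h_d}$, so that $\E(\xi\xi^*)=I$. Then
\[
[1_{\Omega_V}A]=\sum_\alpha e_\alpha\otimes T_\alpha,\qquad
T_\alpha=\E(1_{\Omega_V}x_\alpha\,\xi\xi^*)\in M_d.
\]
Consider the compact convex set of tuples of Hermitian matrices
\[
\cK=\Big\{(a_\alpha+a_\alpha^*)_\alpha:\ a_\alpha\in M_d,\
\sum_\alpha a_\alpha^*a_\alpha\leq64\kappa^2I\Big\}.
\]
It suffices to show that $(T_\alpha)\in\cK$, since we can then take
$\ell=\sum e_\alpha\otimes a_\alpha^*$, for which
$(\Tr\otimes\,\mathrm{id})(\ell\ell^*)=\sum a_\alpha^*a_\alpha$. By the
Hahn--Banach theorem we have to prove that
\begin{equation}\label{eq:dual}
\sum_\alpha\Tr(T_\alpha Z_\alpha)\leq
\max_{(S_\alpha)\in\cK}\sum_\alpha\Tr(S_\alpha Z_\alpha)
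\end{equation}
for all Hermitian $Z_\alpha\in M_d$. By continuity we may suppose that
$D_0=(\sum Z_\alpha^2)^{1/2}$ is invertible. The choice
$a_\alpha=8\kappa Z_\alpha D_0^{-1}$ shows that the right hand side of
(\ref{eq:dual}) is at least $16\kappa\Tr(D_0)$.

To bound the left hand side, let
\[
D=D_0+\sum_\alpha Z_\alpha D_0^{-1}Z_\alpha,\qquad
Y_\alpha=D^{-1/2}Z_\alpha D^{-1/2}.
\]
Then $\Tr(D)=2\Tr(D_0)$. Since $D\geq D_0$, we have
$\sum Z_\alpha D^{-1}Z_\alpha\leq\sum Z_\alpha D_0^{-1}Z_\alpha\leq D$,
which means that $\sum Y_\alpha^2\leq I$. The random variable
$w=1_{\Omega_V}\,\xi^*D\xi/\Tr(D)$ satisfies $0\leq w\leq e^{2q}$ and
$\E(w)\leq1$. Its norm in $L^{q/(q-1)}$ is therefore at most $e^2$. By
H\"older's inequality
\begin{align*}
\sum_\alpha\Tr(T_\alpha Z_\alpha)
&=\E\Big(1_{\Omega_V}\,\xi^*D^{1/2}\Big(\sum_\alpha x_\alpha
Y_\alpha\Big)D^{1/2}\xi\Big)\\
&\leq\Tr(D)\,\E\Big(w\,\Big\|\sum_\alpha x_\alpha Y_\alpha\Big\|\Big)
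\leq2e^2\kappa\Tr(D_0).
\end{align*}
As $e^2<8$, this proves (\ref{eq:dual}).
\end{proof}

We shall apply the proposition to each color separately, with subspaces
$V_i\subset L^\infty(\Omega_i)$, and work in
\[
\cH=\bC^N\otimes V_1\otimes\cdots\otimes V_s\subset
L^2(\Omega_1\times\cdots\times\Omega_s;\bC^N).
\]
From now on $[A]$ denotes the compression to $\cH$. If $A$ has color
$i$, the entries of $[A]$ and of the corresponding $\ell$ act only on
$V_i$. So Lemma \ref{lemma:orth} applies to operators of different
colors. The first consequence is freeness over $M_N$.

\begin{theorem}\label{thm:weak}
Let $A_1\cdots A_m$ be an alternating word in centered Hermitian
contractions. Let $q\geq3m\log N$ and $0<\kappa\leq1$, and suppose that
$\kappa_q(A_k)\leq\kappa$ for all $k$. Then
\[
\|\E(A_1\cdots A_m)\|\leq Cm\big(\sqrt\kappa+e^{-q/2}\big).
\]
\end{theorem}

\begin{proof}
Let $V_i$ be spanned by the products formed by taking at most one entry
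from each letter of color $i$, including the empty product. Then
$\dim V_i\leq(N^2+1)^m\leq e^q$. If $A_k$ has color $i$, Proposition
\ref{prop:creation} gives
\[
B_k:=[1_{\Omega_{V_i}}A_k]=\ell_k+\ell_k^*,\qquad
\nu(\ell_k)\leq8\kappa.
\]
Let $\Lambda_k$ be the spectral projection of $\ell_k\ell_k^*$ for
$(\kappa,\infty)$. Then $\|(1-\Lambda_k)\ell_k\|\leq\sqrt\kappa$, and
$\Lambda_k=\ell_kr_k$ for an operator $r_k$ of norm at most
$\kappa^{-1/2}$. Let $\Lambda_0=\Lambda_{m+1}$ be the projection onto
the constant vectors. Using Lemma \ref{lemma:orth} and (\ref{eq:nu}), we
obtain
\[
\|(1-\Lambda_k)B_k(1-\Lambda_k)\|\leq2\sqrt\kappa,\qquad
\|\Lambda_k\Lambda_{k+1}\|\leq64\sqrt\kappa,
\]
the first for $1\leq k\leq m$ and the second for $0\leq k\leq m$.

Fix a unit vector $u\in\bC^N$, and let $\psi_{m+1}=u$ and
$\psi_k=A_k\psi_{k+1}$. These vectors belong to $\cH$ and have pointwise
length at most $1$, so $\|\psi_k-B_k\psi_{k+1}\|\leq e^{-q/2}$. Put
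$\delta_k=\|(1-\Lambda_k)\psi_k\|$. Then $\delta_{m+1}=0$ and, since
$\|B_k\|\leq1$,
\[
\delta_k\leq e^{-q/2}+2\sqrt\kappa+\|\Lambda_k\psi_{k+1}\|
\leq e^{-q/2}+66\sqrt\kappa+\delta_{k+1}.
\]
The theorem follows because
$|\E(A_1\cdots A_m)u|=\|\Lambda_0\psi_1\|\leq64\sqrt\kappa+\delta_1$.
\end{proof}

\section{Strong Asymptotic Freeness}

All our statements about norms come from the following inequality, whose
conclusion involves only the first moments of the matrices.

\begin{theorem}\label{thm:inverse}
Let $0<\epsilon\leq1$ and $q=25\epsilon^{-1}\log^2N$. Let
$R_1,\dots,R_s$ be independent Hermitian random matrices and let $g$ be
a deterministic matrix. Suppose that
\[
R_i\geq I,\qquad\E(R_i)\leq g,\qquad
\kappa_q(R_i)\kappa_q(R_j)\leq\epsilon^2\quad(i\neq j).
\]
Then, with probability at least $1-N^{-2}$,
\[
R_1^{-1}+\cdots+R_s^{-1}\geq(s-1)g^{-1}-35s\epsilon I.
\]
\end{theorem}

\begin{proof}
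Let $p=\lceil3\epsilon^{-1}\log N\rceil$. Then $q\geq5p\log N$, and so
$4^pe^{-q}\leq8^{-p}\leq\epsilon$. Let $V_i$ be the space of polynomials
of degree at most $p$ in the entries of $R_i^{-1}$. Its dimension is at
most $(N^2+1)^p\leq e^q$. Define $S_i$ to be $R_i$ on $\Omega_{V_i}$ and
$\E(R_i)$ elsewhere, so that $S_i\geq I$.

We first prove an inequality on $\cH$. Apply Proposition
\ref{prop:creation} to $R_i-\E(R_i)$ and multiply on both sides by the
contraction $g^{-1/2}$. By (\ref{eq:nu}) and Lemma \ref{lemma:orth}, we
get operators $\ell_i$ such that, with $t=8\epsilon$,
\[
g^{-1/2}[S_i]g^{-1/2}\leq1+\ell_i+\ell_i^*,\qquad
\|\ell_i^*\ell_j\|\leq t^2\quad(i\neq j).
\]
Now $\ell_i+\ell_i^*\leq t+t^{-1}\ell_i\ell_i^*$, so
$1+\ell_i+\ell_i^*\leq(1+t)(1+t^{-1}\ell_i\ell_i^*)$. The compression of
a positive invertible operator satisfies $[S_i^{-1}]\geq[S_i]^{-1}$.
Therefore
\[
g^{1/2}[S_i^{-1}]g^{1/2}\geq\frac{1-w_iw_i^*}{1+t},\qquad
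\text{where }w_i=\ell_i(t+\ell_i^*\ell_i)^{-1/2}.
\]
We have $\|w_i\|\leq1$, and $\|w_i^*w_j\|\leq t$ for $i\neq j$. The norm
of $\sum w_iw_i^*$ equals that of the block matrix $(w_i^*w_j)_{i,j}$,
so it is at most $1+(s-1)t$. Summing over $i$ and using
$(1-t)/(1+t)\geq1-2t$, we find
\begin{equation}\label{eq:compressed}
\sum_i[S_i^{-1}]\geq(s-1)(1-2t)g^{-1}.
\end{equation}

Next we test (\ref{eq:compressed}) on powers of the random matrix
\[
T=I+\frac1s\Big((s-1)g^{-1}-\sum_iR_i^{-1}\Big),\qquad0\leq T\leq2I.
\]
For a unit vector $u\in\bC^N$, the vector $\psi=T^pu$ lies in $\cH$ and
has pointwise length at most $2^p$. The matrix $S_i^{-1}-R_i^{-1}$ is at
most $I$, and it vanishes outside an event of probability at most
$e^{-q}$. So (\ref{eq:compressed}) gives
\[
\langle\psi,T\psi\rangle\leq(1+2t)\|\psi\|^2+4^pe^{-q}
\leq(1+16\epsilon)\|\psi\|^2+\epsilon.
\]
Let $\mu=\E\tr(T^{2p})$. Averaging over an orthonormal basis of vectors
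$u$ and using Jensen's inequality, we get
\[
\mu^{1+1/(2p)}\leq\E\tr(T^{2p+1})\leq(1+16\epsilon)\mu+\epsilon.
\]
Hence $\mu\leq(1+17\epsilon)^{2p}$. By Markov's inequality, the
probability that $\|T\|$ exceeds $(1+17\epsilon)(1+\epsilon)$ is at most
$N(1+\epsilon)^{-2p}\leq Ne^{-p\epsilon}\leq N^{-2}$. Outside this event
$T\leq(1+35\epsilon)I$, which is the assertion.
\end{proof}

Given independent Hermitian matrices $X_1,\dots,X_s$, let
$x_1,\dots,x_s$ be their images in the reduced free product of the
algebras $L^\infty(\Omega_i;M_N)$ over $M_N$, taken with respect to
$\E$. Thus $x_i$ has the same $M_N$-valued distribution as $X_i$, but
independence has been replaced by freeness. The following is an analogue
for these matrices of the main inequality of \cite{bbv}.

\begin{corollary}
Suppose that $\|X_i\|\leq1$ for all $i$. Let $\theta=v\log N$ if each
$X_i$ satisfies $\rG(v)$, or $\theta=v\log^2N$ if each satisfies
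$\rP(v)$. Then, with probability at least $1-N^{-2}$,
\[
\lmax(X_1+\cdots+X_s)\leq\lmax(x_1+\cdots+x_s)+C_s\theta^{1/4},
\]
where $C_s$ depends only on $s$.
\end{corollary}

\begin{proof}
Let $0<\epsilon\leq1$ and $c=2s+1$. Apply Lemma \ref{lemma:sub} with
$\lambda=\lmax(\sum x_i)+\epsilon$. Since
$c^{-1}\leq G\leq\epsilon^{-1}$, we have
$\epsilon\leq\omega_i-X_i\leq c$ almost surely. The matrices
$R_i=c(\omega_i-X_i)^{-1}$ satisfy $R_i\geq I$ and $\E(R_i)=cg$, and
$R_i$ is a smooth $2c\epsilon^{-2}$-Lipschitz function of $X_i$. Lemma
\ref{lemma:khintchine} gives $\kappa_q(R_i)\leq Cc\epsilon^{-3}\theta$,
with $q$ as in Theorem \ref{thm:inverse}. For
$\epsilon=(Cc\theta)^{1/4}$ that theorem yields
\[
\sum_i(\omega_i-X_i)\geq(s-1)g^{-1}-35cs\epsilon,
\]
that is, $\sum X_i\leq\lambda+35cs\epsilon$. If this value of $\epsilon$
exceeds $1$, the corollary is trivial.
\end{proof}

We now turn to arbitrary polynomials.

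\begin{definition}\label{def:strong}
Let $\bB$ be a deterministic ensemble, possibly empty, and let $\bX$ be
an ensemble. Let $(\bb,\bx)$ be self-adjoint generators of a unital
$C^*$-algebra with a conditional expectation $\phi$ onto
$\cB=C^*(1,\bb)$. We say that $\bX$ \emph{converges strongly to $\bx$
over $\bB$} if, for all non-commutative polynomials $P$ and $Q$,
\begin{enumerate}
\item[(\textit{a})] $\|P(\bB,\bX)\|\to\|P(\bb,\bx)\|$ in probability;
\item[(\textit{b})]
$\|\E P(\bB,\bX)-Q(\bB)\|\to\|\phi(P(\bb,\bx))-Q(\bb)\|$.
\end{enumerate}
\end{definition}

Condition (\textit{b}) says that $\phi$ is the limit of the entrywise
expectation.

\begin{theorem}\label{thm:strong}
Let $\bX_1,\dots,\bX_s$ be independent concentrated ensembles. Suppose
that each $\bX_i$ converges strongly over $\bB$ to $\bx_i$, and that the
conditional expectation of $\cA_i=C^*(1,\bb,\bx_i)$ onto $\cB$ is
faithful. Then $(\bX_1,\dots,\bX_s)$ converges strongly over $\bB$ to
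$(\bx_1,\dots,\bx_s)$ in the reduced free product $\cA$ of the $\cA_i$
over $\cB$. The norms converge almost surely.
\end{theorem}

\begin{proof}
Let $\cL$ be the $C^*$-algebra of uniformly bounded sequences of random
matrices, modulo those whose norms tend to $0$ in probability. The norm
of the class of $(A_N)$ is $\inf\{r:\Pr(\|A_N\|>r)\to0\}$. The
expectation induces a conditional expectation $\E$ from $\cL$ onto the
classes of deterministic sequences. By (\textit{a}) there are embeddings
$\pi_i:\cA_i\to\cL$ which send $(\bb,\bx_i)$ to $(\bB,\bX_i)$. They
agree on $\cB$, which we identify with its image. By (\textit{b}) we
have $\E\circ\pi_i=\phi$. We use the same symbols for the extensions of
these maps to $k\times k$ matrices.

We claim that for every $k$ and all self-adjoint $a_i\in M_k(\cA_i)$,
\begin{equation}\label{eq:order}
\lmax\big(\pi_1(a_1)+\cdots+\pi_s(a_s)\big)\leq\lmax(a_1+\cdots+a_s).
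\end{equation}
By continuity we may suppose that $a_i=P_i(\bb,\bx_i)$, where $P_i$ is a
self-adjoint polynomial with coefficients in $M_k$. Let
$\lambda>\lmax(\sum a_i)$, and take $\omega_i,g\in M_k(\cB)$ from Lemma
\ref{lemma:sub}. Choose $c>1$ with $c^{-1}\leq\omega_i-a_i\leq c$ for
all $i$. Choose also a smooth bounded Lipschitz function
$f:\bR\to[1,\infty)$ with $f(t)=2c/t$ on $[c^{-1},c]$. Represent
$\omega_i$ by a bounded sequence $D_i$ of deterministic Hermitian
matrices, and put
\[
R_i=f\big(D_i-P_i(\bB,\bX_i)\big).
\]
The class of $R_i$ is $2c\,\pi_i((\omega_i-a_i)^{-1})$, so the class of
$\E(R_i)$ is $2cg$. Adding a multiple $o(1)$ of the identity to a
Hermitian representative of $2cg$, we get a representative which
dominates every $\E(R_i)$. Moreover $R_i$ is a smooth function of
$\bX_i$ with a Lipschitz constant independent of $N$. So for each fixed
$\epsilon$, Lemma \ref{lemma:khintchine} gives $\kappa_q(R_i)\to0$ when
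$q=25\epsilon^{-1}\log^2(kN)$. We apply Theorem \ref{thm:inverse} in
dimension $kN$, pass to $M_k(\cL)$, and let $\epsilon\to0$. The result
is
\[
\sum_i\big(\omega_i-\pi_i(a_i)\big)\geq(s-1)g^{-1}.
\]
By Lemma \ref{lemma:sub} this says that $\sum\pi_i(a_i)\leq\lambda$,
which proves (\ref{eq:order}).

It follows from (\ref{eq:order}) that $\sum a_i\mapsto\sum\pi_i(a_i)$ is
a well defined unital completely positive map on the operator system
$\cA_1+\cdots+\cA_s\subset\cA$. Represent $\cL$ faithfully on a Hilbert
space. By Arveson's theorem the map extends to a unital completely
positive map $\pi$ on $\cA$. Its multiplicative domain is a
$C^*$-algebra containing every $\cA_i$, so $\pi$ is a $*$-homomorphism
(see \cite[Theorems 7.5 and 3.18]{pa}). In particular it takes its
values in $\cL$.

We next show that $\E\circ\pi=\phi$. It suffices to prove that $\E\circ\pi$
vanishes on a reduced word. By linearity and continuity we may suppose
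that each letter has the form $P(\bb,\bx_i)-\phi(P(\bb,\bx_i))$ with $P$
self-adjoint. The image of such a letter is the class of the centered
matrix $P(\bB,\bX_i)-\E P(\bB,\bX_i)$. So the assertion follows, after
rescaling, from Lemma \ref{lemma:khintchine} and Theorem \ref{thm:weak}
with $q=3m\log N$.

If $\pi(a)=0$, then $\phi(w^*a^*aw)=\E\pi(w^*a^*aw)=0$ for all $w$, and
hence $a=0$. Thus $\pi$ is isometric. Write $\bX=(\bX_1,\dots,\bX_s)$
and $\bx=(\bx_1,\dots,\bx_s)$. By (\ref{eq:as}), the norm in $\cL$ of
$P(\bB,\bX)$ is $\limsup_N\E\|P(\bB,\bX)\|$. We have therefore proved
that
\[
\limsup_N\E\|P(\bB,\bX)\|=\|P(\bb,\bx)\|,
\]
and that (\textit{b}) holds with the upper limit in place of the limit.
The argument applies to every subsequence, so both upper limits are
limits. Almost sure convergence follows from (\ref{eq:as}).
\end{proof}

Taking $\bB$ empty and using (\ref{eq:as}) for the traces, we obtain the
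following corollary.

\begin{corollary}\label{cor:scalar}
Let $\bX_1,\dots,\bX_s$ be independent concentrated ensembles. Suppose
that for each $i$ there is a self-adjoint tuple $\bx_i$ in a
$C^*$-algebra with a faithful state $\phi$ such that, for every
polynomial $P$,
\[
\|P(\bX_i)\|\to\|P(\bx_i)\|\ \text{in probability},\qquad
\|\E P(\bX_i)-\phi(P(\bx_i))I\|\to0.
\]
Place $\bx_1,\dots,\bx_s$ in the reduced free product. Then almost
surely, for every polynomial $P$,
\begin{align*}
\tr P(\bX_1,\dots,\bX_s)&\longrightarrow\phi(P(\bx_1,\dots,\bx_s)),\\
\|P(\bX_1,\dots,\bX_s)\|&\longrightarrow\|P(\bx_1,\dots,\bx_s)\|.
\end{align*}
\end{corollary}

Some hypothesis on the expectations is needed here, because
deterministic ensembles are concentrated. For unitary matrices the
hypothesis on the norms can be dropped.

\begin{corollary}\label{cor:unitary}
Let $U_1,\dots,U_s$, with $s\geq2$, be independent concentrated
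ensembles of unitary matrices.

\emph{(\textit{i})} If $\|\E(U_i^n)\|\to0$ for all $i$ and all $n\geq1$,
then the traces and norms of all $*$-polynomials in the $U_i$ converge
almost surely to those of free Haar unitaries.

\emph{(\textit{ii})} If $\|\E(U_i)\|\to0$ for all $i$, then
$\|U_1+\cdots+U_s\|\to2\sqrt{s-1}$ almost surely.
\end{corollary}

\begin{proof}
In (\textit{i}), equation (\ref{eq:as}) shows that the eigenvalues of
$U_i$ become uniformly distributed on the circle. So the norm of a
Laurent polynomial in $U_i$ tends to its supremum on the circle, and
Corollary \ref{cor:scalar} applies. For (\textit{ii}), apply the
corollary to the matrices
$\left(\begin{smallmatrix}0&U_i\\U_i^*&0\end{smallmatrix}\right)$, which
have spectrum $\{-1,1\}$ and expectation tending to $0$. The sum of $s$
free centered symmetries is the adjacency operator of the $s$-regular
tree, whose norm is $2\sqrt{s-1}$.
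\end{proof}

\begin{example}
A Haar unitary $W$ satisfies a logarithmic Sobolev inequality with
constant $O(1/N)$; see \cite{me}. Hence so does $W\mathbf{D}W^*$, for
any deterministic ensemble $\mathbf{D}$, and Corollary \ref{cor:scalar}
contains the theorem of Collins and Male \cite{cm}.

By Klartag's theorem \cite{kl}, a log-concave law on $\bR^n$ with
covariance at most $\sigma^2I$ satisfies $\rP(C\sigma\sqrt{\log n})$. So
every ensemble with a log-concave law and $\sigma^2=o(\log^{-5}N)$ is
concentrated.

Concentration is also preserved when we adjoin Lipschitz images, such as
transposes, partial transposes, or the matrices with entries
$N^{-1/2}f(\sqrt Nx_{jk})$ for a smooth Lipschitz function $f$. If the
norms are bounded only with probability tending to $1$, one applies the
results to $\chi(X)$, where $\chi$ is smooth, bounded, Lipschitz, and
equal to the identity on a large interval.
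\end{example}

\begin{remark}\label{rem:sharp}
The amount of concentration that we require is optimal up to a power of
$\log N$. If $W_1,W_2$ are independent Haar unitaries of the same size,
then $W_1\otimes I$ and $I\otimes W_2$ satisfy $\rG(C)$ and all their
non-zero powers are centered, but they commute.

For norms a logarithm is necessary. Let $U_1,U_2,U_3$ be block diagonal,
with $\lceil e^{Kn}\rceil$ independent Haar blocks of size $n$. They
satisfy $\rG(v)$ with $v^2=O(1/n)=O(1/\log N)$. A block moves its first
basis vector by less than $1/20$ with probability at least $e^{-Cn}$. If
$K$ is large, then with probability tending to $1$ this happens for all
three matrices in some block. In that case
$\|U_1+U_2+U_3\|\geq2.85>2\sqrt2$.
\end{remark}

\section{Arbitrary Independent Random Matrices}

Theorem \ref{thm:weak} needs only subgaussian letters, and this can
always be arranged by conditioning. The following lemma is an energy
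increment argument; related decompositions of measures appear in
\cite{au} and \cite{el}. We write $\E_S$ for the expectation conditional
on an event $S$.

\begin{lemma}\label{lemma:pieces}
Let $Z$ be a random vector with $|Z|\leq\rho$, let $v>0$, and let
$0<\eta<1$. There are disjoint events, each of probability at least
$\eta e^{-\rho^2/v^2}$ and of total probability at least $1-\eta$,
conditionally on each of which $Z$ is $Cv$-subgaussian.
\end{lemma}

\begin{proof}
Changing $Z$ pointwise by at most $v$ changes a subgaussian constant by
at most $2v$. So we may suppose that $Z$ takes finitely many values, and
consider only events determined by $Z$. We choose the events one at a
time. Suppose that the event $S_0$ not yet covered has probability
greater than $\eta$. Among its subevents of positive probability, let
$S$ maximize
\[
|\E_SZ|^2+v^2\log\Pr(S).
\]
Comparison with $S_0$ gives $\Pr(S)\geq\eta e^{-\rho^2/v^2}$.

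Let $B\subset S$ have conditional probability $\beta\in(0,1)$, and put
$z=\E_SZ$ and $\Delta=\E_BZ-z$. The mean of $Z$ on $S\setminus B$ is
$z-\beta\Delta/(1-\beta)$. Comparing $S$ with $B$ and with
$S\setminus B$, we get
\[
|\Delta|^2+2\langle\Delta,z\rangle\leq v^2\log\frac1\beta,\qquad
-2\langle\Delta,z\rangle\leq
v^2\frac{1-\beta}{\beta}\log\frac1{1-\beta}\leq v^2.
\]
Thus $|\Delta|^2\leq v^2\log(e/\beta)$. For a unit vector $u$ and $t>0$,
the choice $B=S\cap\{\langle u,Z-z\rangle\geq t\}$ gives
$\beta\leq e^{1-t^2/v^2}$. So $Z$ is $Cv$-subgaussian on $S$.
\end{proof}

If $Z$ is $v$-subgaussian and $B$ is an event of probability $\beta>0$,
then H\"older's inequality with exponent $\log(e/\beta)$ shows that
\begin{equation}\label{eq:shift}
|\E_BZ-\E Z|\leq ev\sqrt{\log(e/\beta)}.
\end{equation}

A \emph{box} is an event $S=S_1\times\cdots\times S_s$. Conditionally on
a box the colors remain independent. For a word $w$ in colored matrices,
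let $\phi_S(w)\in M_N$ be its expectation in the free product of the
algebras $L^\infty(S_i;M_N)$ over $M_N$. This is the value that freeness
predicts from the separate conditional laws. We write
$\|A\|_2=\tr(A^*A)^{1/2}$.

\begin{theorem}\label{thm:arbitrary}
For all $s$, $m$ and $0<\epsilon<1$ there is a constant $K$ with the
following property. Let $N\geq2$, let $\Omega_1,\dots,\Omega_s$ be any
probability spaces, and let $\cW$ be a set of at most $m$ words, of
length at most $m$, in colored $N\times N$ contractions. Then there are
disjoint boxes, each of probability at least $N^{-KN}$ and of total
probability at least $1-\epsilon$, such that each of these boxes $S$
satisfies
\[
\|\E_S(w)-\phi_S(w)\|_2\leq\epsilon\qquad\text{for all }w\in\cW.
\]
\end{theorem}

\begin{proof}
Let $0<\theta\leq1/(3m)$ be a constant to be chosen, and put
\[
\eta=\frac{\epsilon}{sm},\qquad
v_r=\frac{\theta^{m+1-r}}{\sqrt{\log N}}\quad(1\leq r\leq m).
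\]
In this proof the implied constants depend only on $s$, $m$ and
$\epsilon$. We construct a tree of boxes of depth $m$. A box of depth
$r-1$ carries lists $\cW_1,\dots,\cW_r$ of alternating words in
contractions, and the words of $\cW_r$ have length at most $m+1-r$. The
root is the whole space, and $\cW_1$ is obtained from $\cW$ by
multiplying together adjacent letters of the same color.

Given a box of depth $r-1$, apply Lemma \ref{lemma:pieces} on its $i$-th
factor, with $v=v_r$, to the tuple of all letters of color $i$ in
$\cW_1,\dots,\cW_r$. The products of the resulting events are its
children, and they inherit its lists. On a child $S'$, for
$w=A_1\cdots A_n\in\cW_r$, let
\[
b_k=\E_{S'}(A_k),\qquad w^\circ=(A_1-b_1)\cdots(A_n-b_n).
\]
Then $w-w^\circ$ is a signed sum of $2^n-1$ products, in each of which
some $A_k$ has been replaced by $b_k$. Absorb the $b_k$ into neighboring
letters and merge adjacent letters of the same color. Each product
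becomes a deterministic matrix or a shorter alternating word in
contractions. These shorter words form the list $\cW_{r+1}$ of $S'$. In
particular $\cW_{m+1}$ is empty.

There are $O(1)$ letters at each stage, so the lemma is always used with
$\rho^2=O(N)$. A box of depth $r$ therefore has conditional probability
at least $\exp(-O(N/v_r^2))$ in its parent. Hence the boxes of depth $m$
have probability at least $N^{-KN}$, where $K=O(\theta^{-2m})$. They
cover all but $sm\eta=\epsilon$ of the space.

Fix a box $S$ of depth $m$. By construction, each word of $\cW$ is a
deterministic matrix plus a signed sum of $O(1)$ products $w^\circ$.
This identity also holds in the free product. So it is enough to show
that $\E_S(w^\circ)$ and $\phi_S(w^\circ)$ are small.

Suppose that $w\in\cW_r$, and let $S'$ be the box of depth $r$
containing $S$. If $r=m$, then $b_k=\E_S(A_k)$. If $r<m$, then
$\log(e/\Pr(S\mid S'))=O(N/v_{r+1}^2)$. Since $A_k$ is
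$Cv_r$-subgaussian on $S'$, equation (\ref{eq:shift}) gives
\[
\|b_k-\E_S(A_k)\|_2=O(v_r/v_{r+1})=O(\theta).
\]
Both $\E_S$ and $\phi_S$ are trace preserving conditional expectations
on tracial algebras. So replacing each $b_k$ by $\E_S(A_k)$ changes
$\E_S(w^\circ)$ and $\phi_S(w^\circ)$ by $O(\theta)$ in the norm
$\|\cdot\|_2$. After this replacement the value of $\phi_S$ is $0$.

All the letters were included at the last stage, so they are
$Cv_m$-subgaussian on $S$. Take $q=\theta^{-1}\log N$. By Lemma
\ref{lemma:khintchine}, the real and imaginary parts of the letters have
$\kappa_q=O(\sqrt\theta)$ on $S$. Theorem \ref{thm:weak} now shows that
the value of $\E_S$ is $O(\theta^{1/4})$. It remains to choose $\theta$
small enough.
\end{proof}

\begin{remark}
The theorem uses at most $N^{KN}$ boxes, whereas making the matrices
nearly constant may require $e^{cN^2}$ boxes. The bound $N^{-KN}$ cannot
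be replaced by $e^{-o(N)}$. Indeed, let $X$ and $Y$ be diagonal with
independent uniform signs, so that $XYXY=I$. If their $j$-th entries
have means $a_j$ and $b_j$ on a box $S$, then the $j$-th entry of
$\phi_S(XYXY)$ is $a_j^2+b_j^2-a_j^2b_j^2$. If $\Pr(S)\geq e^{-o(N)}$,
then (\ref{eq:shift}) gives $\sum_j(a_j^2+b_j^2)=o(N)$, and so
$\|\phi_S(XYXY)\|_2\to0$.
\end{remark}

\section{Fluctuations and the Transpose}

In this section the letters are centered colored contractions, not
necessarily Hermitian. We assume that for each color the tuple of
letters of that color satisfies $\rP(v)$ with $v^2\leq K/N$. Up to
scaling, this holds for centered polynomials in an ensemble with such a
Poincar\'e inequality, its transposes, and bounded deterministic
matrices. By repeated centering, the trace of any polynomial in several
such ensembles is a constant plus a linear combination of traces of
single letters and of cyclically alternating words. We denote the
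$r$-th classical cumulant by $k_r$.

\begin{theorem}\label{thm:second}
Let each of $W_1,\dots,W_r$ be a single letter or a cyclically
alternating word, and let $W_1$ have length at least $2$.

\emph{(\textit{i})} The cumulant $k_r(\Tr W_1,\dots,\Tr W_r)$ is $O(1)$
for $r\leq2$, and it is $O(N^{-1/2})$ for $r\geq3$.

\emph{(\textit{ii})} If $W_1=A_1\cdots A_m$ and $W_2=B_1\cdots B_n$,
then
\begin{align*}
k_2(\Tr W_1,\Tr W_2)=\delta_{m,n}\,c_n\sum_{k=1}^n\Big\{&
\Tr\prod_{i=1}^n\E(A_i\otimes B_{k-i}^t)\\
&+\Tr\prod_{i=1}^n\E(A_i\otimes B_{k+i})\Big\}+O(N^{-1/2}).
\end{align*}
Here the indices are taken modulo $n$, the products are in increasing
order of $i$, $c_2=1/2$, and $c_n=1$ otherwise.

The implied constants depend only on $K$ and the number of letters.
\end{theorem}

\begin{proof}
We begin with a bound on cumulants, obtained by iterating the Poincar\'e
inequality as in higher order concentration \cite{aw}. Let $Z$ be the
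real vector of coordinates of all letters of one color. Define the
symmetric tensors $Q_j(z)$, the Appell polynomials of $Z$, by
\[
\frac{e^{\langle t,z\rangle}}{\E e^{\langle t,Z\rangle}}
=\sum_{j\geq0}\frac{\langle Q_j(z),t^{\otimes j}\rangle}{j!}.
\]
Then $\E Q_j(Z)=0$ for $j\geq1$, and
$\partial_a\langle Q_j,T\rangle=j\langle Q_{j-1},T(a,\cdot)\rangle$ for
a symmetric tensor $T$. By induction $\rP(v)$ gives
$\|\langle Q_j(Z),T\rangle\|_{L^2}\leq j!\,v^j|T|$. Differentiating
$\log\E e^{\langle t,Z\rangle}$ shows that
$k_{j+1}(\xi,Z,\dots,Z)=\E(\xi\,Q_j(Z))$ for every linear function $\xi$
of $Z$. Hence
\begin{equation}\label{eq:slice}
|k_{j+1}(\xi,Z,\dots,Z)|\leq j!\,v^j\|\xi\|_{L^2}.
\end{equation}

Expand the traces of the words of length at least $2$ as sums over
matrix indices. By the formula of Leonov and Shiryaev \cite{ls}, the
cumulant in (\textit{i}) is a sum $\sum_\pi k_\pi$ over those partitions
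$\pi$ of the set of letters which connect all $r$ words. Here each block
$V$ of $\pi$ gives the tensor $T_V$ of joint cumulants of the entries of
its letters, with the trace in place of the entries for a one-letter
word. The number $k_\pi$ is the contraction of these tensors. It
vanishes unless every block has a single color and at least two
elements. Since the words are cyclically alternating, each index is then
shared by two \emph{different} blocks. Contracting two tensors along all
their shared indices gives a tensor whose Euclidean norm is at most the
product of their norms. Thus $|k_\pi|\leq\prod_V|T_V|$.

Let $b$ be the number of letters of $V$ which lie in words of length at
least $2$. If $V$ has no other letters, we apply (\ref{eq:slice}) to
each entry $\xi$ of one letter and sum the squares. This gives
$|T_V|=O(N^{1-b/2})$. If $V$ contains a one-letter word $B$, we take
$\xi=\Tr(B)$, for which $\|\xi\|_{L^2}=O(v\sqrt N)=O(1)$. Each further
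trace costs a factor $|I|=\sqrt N$, and so $|T_V|=O(N^{-b/2})$. In all
cases $|T_V|=O(1)$. If there is a one-letter word, connectedness forces
a block of the second kind with $b\geq1$. Therefore $k_\pi=O(N^{-1/2})$
unless all words have length at least $2$ and $\pi$ is a pairing.

Let $V=\{A,B\}$ be a pair, so that $T_V=(\E(a_{ij}b_{kl}))$. As a matrix
with rows $(i,j)$ and columns $(k,l)$, it has operator norm
$O(v^2)$. As a matrix with rows $i$ and columns $(j,k,l)$, it has
operator norm $O(v)$. Indeed, for a unit vector $u$, (\ref{eq:slice})
gives
\[
\sum_{j,k,l}\big|\E\big((u^*A)_j\,b_{kl}\big)\big|^2
\leq Cv^2\E|u^*A|^2\leq Cv^2.
\]
The same holds with any other single index in place of $i$. Suppose now
that two pairs share exactly one index, or exactly three, or exactly the
two indices of one letter. If we contract these two pairs first, the
bounds on the operator norms show that $k_\pi=O(N^{-1/2})$.

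For the remaining pairings, two pairs which share an index either share
all four, or share one index of each of their letters. In both cases, if
two letters are cyclically adjacent, then so are their partners. Thus
the involution $\pi$ maps each word onto a word by a rotation or a
reflection. Since $\pi$ connects all the words, $r\leq2$. This proves
(\textit{i}).

When $r=2$, we conclude that $m=n$ and that, for some $k$, the partner
of $A_i$ is $B_{k+i}$ for all $i$, or $B_{k-i}$ for all $i$. In the
first case $k_\pi=\Tr\prod_i\E(A_i\otimes B_{k+i})$. In the second we
use $\Tr(W_2)=\Tr(W_2^t)$ and obtain
$k_\pi=\Tr\prod_i\E(A_i\otimes B_{k-i}^t)$. These $2n$ pairings are
distinct when $n\geq3$, and each is listed twice when $n=2$. This proves
(\textit{ii}).
\end{proof}

\begin{remark}
The two sums in (\textit{ii}) correspond to the spoke diagrams and the
reversed spoke diagrams. To recover the known rules, suppose that the
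letters of each color are orthogonally invariant. Let $F$ be the flip on
$\bC^N\otimes\bC^N$, and let $J$ be the projection onto the line spanned
by $\sum_ju_j\otimes u_j$, where $(u_j)$ is the standard basis. Then
$\E(A\otimes B)=\alpha I+\beta F+\gamma J$. Taking traces against $I$,
$F$ and $J$ gives $\alpha=O(N^{-2})$ and
\[
N\beta=\E\tr(AB)+O(N^{-1}),\qquad\gamma=\E\tr(AB^t)+O(N^{-1}).
\]
So the covariance in (\textit{ii}) becomes
\[
\delta_{m,n}\sum_{k=1}^n\Big\{\prod_{i=1}^n\E\tr(A_iB_{k-i})
+\prod_{i=1}^n\E\tr(A_iB_{k+i}^t)\Big\}+O(N^{-1/2}),
\]
which is the rule of real second order freeness. (The terms with $F$
contribute only when $n=2$, and there they make up for the factor
$c_2$.) Under unitary invariance $\gamma=0$, and only the complex rule
remains. Without invariance the same diagrams occur, but a spoke carries
the whole operator $\E(A\otimes B)$.
\end{remark}

Finally, Mingo and Popa \cite{mp2} asked whether complex second order
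freeness can hold without real second order freeness, for ensembles
which have a second order limit distribution jointly with their
transposes. In their terminology these have a \emph{second order limit
$t$-distribution}. It can, because the complex rule does not depend on
the choice of a basis, while the transpose does.

\begin{proposition}
There are two ensembles with a second order limit $t$-distribution which
are asymptotically complex second order free, but not asymptotically
real second order free.
\end{proposition}

\begin{proof}
Let $D$ be diagonal with entries $\pm1$ and $|\Tr(D)|\leq1$, and let $W$
be a Haar unitary. By \cite{mss}, the pair $(D,WDW^*)$ has a second
order limit distribution and is asymptotically complex second order
free. Any two symmetries are simultaneously unitarily equivalent to
direct sums of real symmetric blocks of size at most $2$, determined by
the principal angles between their eigenspaces. Let $(A,B)$ be this
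normal form of $(D,WDW^*)$, with the blocks in a fixed order.

Traces of words are unchanged, so $A$ and $B$ are asymptotically complex
second order free. Since $A^t=A$ and $B^t=B$, they have a second order
limit $t$-distribution. The complex rule shows that the variance of
$\Tr((A-\tr A)(B-\tr B))$ tends to $1$, whereas the real rule would give
the limit $2$.
\end{proof}

\emph{We do not know whether Theorem \ref{thm:strong} remains true under
$\rG(v_N)$ with only $v_N^2\log N\to0$. By Remark \ref{rem:sharp}, this
would be the best possible condition.}

\end{document}
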